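\documentclass[3p,preprint,11pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\begin{frontmatter}

\title{Modulus duality, exponential intersection tails, and continuous
symmetry breaking on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the duality of $2$-modulus, a graph is transient exactly when it carries a random infinite path whose overlap with an independent copy has finite mean. We show that the overlap can be given an exponential tail on every bounded degree graph that satisfies an isoperimetric inequality of dimension greater than two. The threshold two is optimal. It follows that three properties of a transitive graph are equivalent: transience, exponential intersection tails, and spontaneous magnetization of the XY model at low temperature.
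\end{abstract}

\end{frontmatter}

\section{Introduction}

Suppose that two travelers leave the origin of $\mathbb{Z}^3$ for infinity. They choose their routes independently, by the same random rule, and wish to share as few vertices as possible. Which rule should they use?

A first attempt is to follow a discretized ray in a uniformly random direction. A vertex $v$ is then used with probability $O(|v|^{-2})$, so the expected overlap is finite. However, a ray has only polynomially many initial segments of length $n$, and the tail of the overlap is polynomial. A second attempt is to increase a randomly chosen coordinate at every step. The routes now separate quickly, but their difference is a recurrent planar walk, and they meet infinitely often.

Benjamini, Pemantle and Peres~\cite{BPP} found a rule that is both fast and random at every scale, and for which the overlap has an exponential tail. A graph admitting such a rule is said to have \emph{exponential intersection tails} (EIT). This is the property that makes second moment arguments over paths work. It gives transience of percolation clusters~\cite{BPP}, recovery of group elements from noisy differences~\cite{AMMSS}, and continuous symmetry breaking~\cite{GS}.

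EIT implies transience, and the converse fails for general graphs. Does it hold for every Cayley graph, or every transitive graph? A companion question asks for a converse to the Mermin--Wagner theorem: does the XY model magnetize on every transient transitive graph? The known constructions use coordinates or exponentially growing subtrees (see Section~\ref{sec:related}), and a group of intermediate growth offers neither.

This paper answers both questions. The starting point is the viewpoint of Albin, Brunner, Perez, Poggi-Corradini and Wiens~\cite{ABPPW}, in which min-cut and effective conductance are instances of one convex program, the modulus, whose Lagrange dual places weights on the members of a family.

\begin{itemize}
\item We state the main result: a bounded degree graph with an isoperimetric inequality of dimension $d>2$ has EIT (Theorem~\ref{thm:main}).
\item We apply the duality of $1$-modulus twice, to walks and to cuts. This turns an isoperimetric inequality into a single law on walks that leaves all finite sets at nearly the rate which the inequality suggests (Section~\ref{sec:dual}).
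\item We iterate this step over a sequence of scales, discarding walks that accumulate anywhere, and deduce the main result (Section~\ref{sec:hier}).
\item We prove that the XY model magnetizes on all these graphs, and that transience, EIT and magnetization are equivalent for transitive graphs (Section~\ref{sec:conn}).
\end{itemize}

\section{The modulus and the overlap of paths}

\subsection{Graphs, walks, and densities}

Throughout, $G=(V,E)$ is an infinite connected simple graph with degrees at most $\Delta$. It satisfies an \emph{isoperimetric inequality of dimension $d$} if, for some $c_0>0$,
\begin{equation}\label{eq:iso}
|\partial S|\ge c_0|S|^{1-1/d}\qquad\text{for all finite }S\subset V,
\end{equation}
where $\partial S$ is the set of edges with exactly one end in $S$.

For a finite walk $\omega$ with at least one step, let $\N(\omega,v)$ be the number of steps of $\omega$ having $v$ as an endpoint. A \emph{density} is a function $\rho:V\to[0,\infty)$, and the \emph{$\rho$-length} of $\omega$ is
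\[
\rho(\omega):=\sum_v\N(\omega,v)\rho(v).
\]
It is additive under concatenation, invariant under reversal, and at least the sum of $\rho$ over the vertices visited. We write $\rho\cdot u=\sum_v\rho(v)u(v)$, and $K\rho(x)=K(x,\cdot)\cdot\rho$ for a kernel $K$.

\subsection{Overlap and the main theorem}

Let $\Gamma(x)$ be the family of infinite simple paths starting at $x$, and let $|\gamma\cap\gamma'|$ count common vertices. The graph has EIT if $e^{\theta|\gamma\cap\gamma'|}$ is $\mu\times\mu$-integrable for some $\theta>0$ and some probability measure $\mu$ on some $\Gamma(x)$. The same then holds for the number of common edges.

\begin{theorem}\label{thm:main}
Suppose that $G$ satisfies~\eqref{eq:iso} with $d>2$. There are $\theta=\theta(d,c_0,\Delta)>0$ and probability measures $\mu_x$ on $\Gamma(x)$ such that
\[
\iint e^{\theta|\gamma\cap\gamma'|}\,d\mu_x(\gamma)\,d\mu_y(\gamma')\le2\qquad\text{for all }x,y\in V.
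\]
\end{theorem}

The recurrent graph $\mathbb{Z}^2$ shows that $d=2$ is not enough.

\begin{remark}
The normalized dual variables of the $2$-modulus form a random walk of least expected overlap~\cite{ABPPW,AP}. Theorem~\ref{thm:main} is also a modulus bound. Let $\rho\ge0$ be defined on finite sets $A\subset V$, and call it admissible if $\sum_{A\subset\gamma}\rho(A)\ge1$ for all $\gamma\in\Gamma(x)$. With $\epsilon=e^\theta-1$, the theorem gives $\sum_A\epsilon^{|A|}\mu_x(A\subset\gamma)^2\le2$. By Cauchy--Schwarz, every admissible $\rho$ has energy $\sum_A\epsilon^{-|A|}\rho(A)^2\ge1/2$.
\end{remark}

\subsection{Block systems}

The proof repeatedly replaces the edges of $G$ by longer walks. A \emph{block system} consists of the following data.
\begin{itemize}
\item A set $\B$ of \emph{blocks}. Each block $\omega$ has a start $\omega^-\in V$ and an end $\omega^+\in V$, and these are exchanged by an involution $\omega\mapsto\bar\omega$. The number of blocks starting at each vertex is finite and nonzero.
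\item Weights $\sigma(\omega)=\sigma(\bar\omega)>0$ such that $m(x):=\sum_{\omega^-=x}\sigma(\omega)\ge1$. We write $P_x$ for the probability measure $\sigma/m(x)$ on blocks starting at $x$, and $E_x$ for its expectation.
\item A symmetric relation, called \emph{conflict}, between blocks with the same start. For every $\omega$ starting at $x$, the blocks in conflict with $\omega$ have $P_x$-measure at most $1/100$.
\end{itemize}
For a measure $\nu$ on objects with a start and an end, $\nu(\partial S)$ denotes the measure of those that start in $S$ and end outside $S$. An object \emph{crosses} $S$ if exactly one of its two ends is in $S$. A nonincreasing function $\phi:[2,\infty)\to(0,\infty)$ is a \emph{profile} of the system if
\[
\sigma(\partial S)\ge\phi(s)\,m(S)\qquad\text{whenever }m(S)\le s.
\]

\section{Lagrange duality and fast runs}\label{sec:dual}

In this section we fix a block system with profile $\phi$, and parameters $L\ge1$ and $0<a\le1/9$. The goal is to concatenate about $L$ blocks, without conflicts and without losing their randomness, so that the profile is multiplied by nearly $L$. The constants $c,C>0$ of this section are universal.

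\subsection{Avoiding conflicts}

\begin{lemma}\label{lem:coupling}
Let $Q,Q'$ be probability measures of full support on a finite set with a symmetric conflict relation. Suppose that each element conflicts with a set of $Q$-measure and $Q'$-measure at most $1/50$. Then $Q$ and $Q'$ have a coupling $h\cdot(Q\times Q')$ such that $0\le h\le2$, $h$ vanishes on conflicting pairs, and
\[
\int|h(u,\cdot)-1|\,dQ'\le\tfrac12,\qquad \int|h(\cdot,v)-1|\,dQ\le\tfrac12\qquad\text{for all }u,v.
\]
The function $h$ depends continuously on $(Q,Q')$ and is transposed when $Q$ and $Q'$ are exchanged.
\end{lemma}

\begin{proof}
Sample $(u,v)$ from $Q\times Q'$, and keep it if it is not a conflict. Given a conflict $(u,v)$, let $(u',v')$ have law $Q\times Q'$ conditioned on none of $(u,v')$, $(u',v)$, $(u',v')$ being a conflict. This condition has probability at least $47/50$. Add to $Q\times Q'$ the signed measure
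\[
\sum_{(u,v)\text{ conflict}}Q(u)Q'(v)\,\mathbb{E}\big[\delta_{(u,v')}+\delta_{(u',v)}-\delta_{(u,v)}-\delta_{(u',v')}\big].
\]
The marginals do not change, and the third term removes all mass from conflicts. Each of the other three terms lives on nonconflicting pairs and has density at most $1/47$. Thus $0\le h\le1+2/47$, and the two integrals, each twice the integral of $(h-1)^+$, are at most $4/47$. The last assertion is clear from the formula.
\end{proof}

\subsection{Drifts and runs}

A \emph{drift} is a function $f:\B\to[-a,a]$ with $f(\bar\omega)=-f(\omega)$. Put
\[
\Div f(x)=\sum_{\omega^-=x}\sigma(\omega)f(\omega),\qquad \sigma_f=(1+f)\sigma,\qquad m_f=m+\Div f.
\]
Let $Q_{f,x}=\sigma_f/m_f(x)$, a probability measure on blocks starting at $x$. Then
\begin{equation}\label{eq:tilt}
\tfrac23P_x\le Q_{f,x}\le\tfrac{1+a}{1-a}P_x\le\tfrac32P_x.
\end{equation}
Let $h_x^{f,f'}$ be the function given by Lemma~\ref{lem:coupling} for $Q_{-f,x}$ and $Q_{f',x}$. Finally, set
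\[
b_f=\frac{m}{2L}+2(\Div f)^+,\qquad n_f=m_f-b_f=m-\frac m{2L}-|\Div f|.
\]
Note that $n_f=n_{-f}>0$.

A \emph{run} with drift $f$ is generated as follows. Its start $x_0$ has the (infinite) distribution $b_f$, and its first block has law $Q_{f,x_0}$. After a block $\omega$ ending at $x$, the run stops with probability
\[
b_{-f}(x)/m_{-f}(x)\ge1/(3L).
\]
Otherwise it continues with a block of law $h_x^{f,f}(\bar\omega,\cdot)\,Q_{f,x}$. The resulting measure $R_f$ gives to the run $(\omega_1,\dots,\omega_r)$, with successive endpoints $x_0,\dots,x_r$, the weight
\begin{equation}\label{eq:run}
\frac{b_f(x_0)}{m_f(x_0)}\;\prod_{i=1}^r\sigma_f(\omega_i)\;\prod_{i=1}^{r-1}\frac{n_f(x_i)\,h_{x_i}^{f,f}(\bar\omega_i,\omega_{i+1})}{m_f(x_i)\,m_{-f}(x_i)}\;\frac{b_{-f}(x_r)}{m_{-f}(x_r)}.
\end{equation}
Reversal therefore carries $R_f$ to $R_{-f}$. In particular, the end of a run has distribution $b_{-f}$, and for finitely supported $u$,
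\begin{equation}\label{eq:progress}
\int\big(u(x_0)-u(x_r)\big)\,dR_f=u\cdot(b_f-b_{-f})=2\,u\cdot\Div f.
\end{equation}

\subsection{One law for all cuts}

Let $\F$ be the set of drifts with $\Div f\le m/L$. It is compact in the product topology. For finite $S$, define
\[
X(S,f):=L\,R_f(\text{the run crosses }S)=L\,R_f(\partial S)+L\,R_{-f}(\partial S).
\]
This is continuous in $f$, because the number of blocks in a run has a uniformly geometric tail.

We regard $X$ as the usage matrix of a $1$-modulus problem. Its objects are the sets $S$, and its densities are measures on $\F$. The next lemma bounds this modulus through the dual problem.

\begin{lemma}\label{lem:minimax}
For each $s\ge2$ there is a probability measure $\pi_s$ on $\F$ such that
\[
\int X(S,f)\,d\pi_s(f)\ge\chi\, m(S)\quad\text{whenever }m(S)\le s,\qquad\chi:=\frac{c\min\{1,aL\phi(2s)\}}{\log s}.
\]
\end{lemma}

\begin{proof}
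By compactness it suffices to treat finitely many sets $S$. By separation of convex sets, it then suffices to show that for any multipliers $\lambda(S)\ge0$ on these sets, some $f\in\F$ satisfies
\[
\sum_S\lambda(S)X(S,f)\ge\chi\sum_S\lambda(S)m(S).
\]
Put
\[
F(x)=\sum_S\lambda(S)1_S(x),\qquad D(x,y)=\sum_S\lambda(S)|1_S(x)-1_S(y)|.
\]
The required inequality reads
\begin{equation}\label{eq:dualgoal}
L\int D(x_0,x_r)\,dR_f\ge\chi\,F\cdot m.
\end{equation}

On the finite set $W=\{F>0\}$ consider the Jaccard pseudometric
\[
J(x,y)=D(x,y)\big/\lambda\{S:x\in S\text{ or }y\in S\}.
\]
If $J(x,y)\le1/2$, then $\lambda\{S:x,y\in S\}\ge F(x)/2$. Since $\sum_y m(y)\lambda\{S:x,y\in S\}\le sF(x)$, every closed $J$-ball of radius $1/2$ has $m$-measure at most $2s$. In particular it has at most $2s$ points.

We use the random partition of~\cite{CKR}, in the form of~\cite[Lemma~3.1]{MN}. For each $\Lambda>0$, a finite metric space has a random partition into cells of diameter at most $\Lambda$ with the following property. For $0<\tau\le\Lambda/8$, each closed ball $B(x,\tau)$ lies in a single cell with probability at least
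\[
\big(|B(x,\Lambda/8)|/|B(x,\Lambda)|\big)^{16\tau/\Lambda}.
\]
Apply this to the metric quotient of $(W,J)$, with $\Lambda=1/2$ and $\tau=1/(32\log(2s))$. We obtain a partition of $W$ into cells of $m$-measure at most $2s$, and a set $W_0\subset W$, such that
\[
\sum_{x\in W_0}F(x)m(x)\ge e^{-1}F\cdot m,
\]
and $D(x,y)\ge\tau F(x)$ whenever $x\in W_0$ and $y\in V$ is outside the cell of $x$. (For $y\notin W$ we have $D(x,y)=F(x)$.)

Let $\eta=\min\{1/L,a\phi(2s)\}$. Every subset $A$ of a cell satisfies $a\sigma(\partial A)\ge\eta\,m(A)$. By max-flow min-cut, we can send $\eta\,m(x)$ units from each $x\in W_0$ along paths of blocks, each stopped on first leaving its cell, so that every block $\omega$ carries at most $a\sigma(\omega)$. Different cells do not compete, since each uses only blocks that start in it.

Let $U$ be a union of cells, and keep only the paths that start in $U$ and end outside $U$. If each cell is put in $U$ independently with probability $1/2$, each path is kept with probability at least $1/4$. Hence, for some $U$,
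\[
\sum_{\text{kept paths}}(\text{amount carried})\,F(\text{start})\ge\frac{\eta}{4e}\,F\cdot m.
\]
Let $g(\omega)$ be the total amount that the kept paths send through $\omega$, and put $f(\omega)=(g(\omega)-g(\bar\omega))/\sigma(\omega)$. This is a drift with $\Div f\le\eta m$, so $f\in\F$.

The function $u(x)=\min_{y\notin U}D(x,y)$ is finitely supported and $1$-Lipschitz for $D$. It vanishes at the end of each kept path and is at least $\tau F$ at its start. By~\eqref{eq:progress},
\[
\int D(x_0,x_r)\,dR_f\ge2\,u\cdot\Div f\ge\frac{\tau\eta}{2e}\,F\cdot m,
\]
which proves~\eqref{eq:dualgoal}.
\end{proof}

Let $\pi=\sum_{i\ge1}\pi_{2^i}/(i(i+1))$, and define
\[
R:=L\int(R_f+R_{-f})\,d\pi(f).
\]
Here each run remembers its drift, and reversal negates the drift. The measure $R$ is invariant under reversal. The start and the end of a run both have distribution
\begin{equation}\label{eq:mprime}
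m':=m+2L\int|\Div f|\,d\pi(f),\qquad m\le m'\le2Lm.
\end{equation}

\begin{lemma}\label{lem:expansion}
For all finite $S$ we have $R(\partial S)\ge\sigma(\partial S)/(5L)$. Moreover, for $s\ge2$ and $m'(S)\le s$,
\begin{equation}\label{eq:psi}
R(\partial S)\ge\psi(s)\,m'(S),\qquad\psi(s):=\frac{c\min\{1,aL\phi(4s)\}}{\log^3s}\le1.
\end{equation}
\end{lemma}

\begin{proof}
A run consisting of the single block $\omega$ has $R_f$-weight at least $\frac1{2L}\cdot\frac23\sigma(\omega)\cdot\frac1{3L}$. This gives the first assertion.

Next, $R(\partial S)=\int X(S,f)\,d\pi$. Using $\pi_{2^i}$ with $s\le2^i<2s$, we get~\eqref{eq:psi} with $m(S)$ in place of $m'(S)$. For $f\in\F$, equation~\eqref{eq:progress} with $u=1_S$ gives
\[
\sum_{x\in S}|\Div f(x)|=2\sum_{x\in S}(\Div f(x))^+-\sum_{x\in S}\Div f(x)\le\frac{2m(S)}L+\frac{X(S,f)}{2L}.
\]
Thus $m'(S)\le5m(S)+R(\partial S)$, and~\eqref{eq:psi} follows after decreasing $c$.
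\end{proof}

\subsection{Chains of runs}

Suppose that a run with drift $f$ ends at $x$ with the block $\omega$. We follow it by a run starting at $x$ whose density with respect to $R$ is
\[
h_x^{f,f'}(\bar\omega,\omega')/m'(x),
\]
where $f'$ and $\omega'$ are the drift and first block of the new run. Given $f'$, the first block of an $R$-run from $x$ has law $Q_{f',x}$, so this is a probability density. Let $R^{(t)}$ be the measure on \emph{chains} of $t$ runs obtained in this way, with first run distributed as $R$. Its density with respect to $R^{\otimes t}$ is a product of symmetric factors. The following facts come from this, \eqref{eq:tilt} and~\eqref{eq:run}.

\begin{itemize}
\item[(C1)] $R^{(t)}$ is invariant under reversal. Deleting the first or the last run gives $R^{(t-1)}$. If $\omega,\omega'$ are consecutive blocks of a chain, then $\bar\omega$ and $\omega'$ do not conflict.
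\item[(C2)] Given its start $x$, the first block has law at most $\frac{1+a}{1-a}P_x$. Given the whole past, the current position $x$, and that there is a next block, that block has law at most $3P_x$.
\item[(C3)] Mark one block of a chain, using counting measure. The marked block then has distribution $2Lt\sigma$. Condition on the \emph{mark}, meaning this block, its drift, and the index of its run. Then the part after it and the reversed part before it are independent, and each evolves by the rules above.
\end{itemize}

To see (C3), note that the weight~\eqref{eq:run} factors as $\sigma_f(\omega_i)$ times the probability of the forward continuation with drift $f$, times the probability of the reversed continuation with drift $-f$. Then use $\sigma_f+\sigma_{-f}=2\sigma$.

\begin{lemma}\label{lem:spread}
Let $s\ge2$ and $t\ge T(s):=\lceil C\psi(s)^{-2}\log s\rceil$. Suppose that a run starts at $x$, with a probability density at most $2/m'(x)$ with respect to $R$, and is continued to a chain of $t$ runs. Then the chain ends at any given $y$ with probability at most $9m'(y)/s$.
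\end{lemma}

\begin{proof}
This is a version of Nash's argument. Let $H$ be the doubly stochastic operator on $L^2(R)$ that maps the density of one run to the density of the next. For a function $v$ on $V$, let $v^-$ and $v^+$ be its values at the start and the end of a run. All norms are in $L^2(R)$, and $\|v\|:=\|v^\pm\|$.

Let $u$ be a probability density. Write $u=v^++w$, where $v(x)$ is the mean of $u$ over runs ending at $x$. Then $Hu=v^-+Hw$, and $Hw$ has mean zero over the runs starting at each vertex. In computing $Hw$ we may replace $h$ by $h-1$, so Lemma~\ref{lem:coupling} and the Schur test give $\|Hw\|\le\frac12\|w\|$. Hence $\|u\|^2-\|Hu\|^2\ge\frac34\|w\|^2$. Decomposing $Hu=v_1^++w_1$ in the same way, we find
\[
\mathcal D:=\|u\|^2-\|H^2u\|^2\ge\tfrac34\big(\|w\|^2+\|w_1\|^2\big).
\]
Since $v^--v_1^+=w_1-Hw$, we have $\|v^--v_1^+\|^2\le\frac53\mathcal D$. By reversal, the same bound holds for $v^+-v_1^-$. Thus $g=v+v_1$ satisfies $\|g^--g^+\|^2\le7\mathcal D$, and $g\cdot m'=2$.

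The support of $g_0=\max\{g-2/s,0\}$ has $m'$-measure at most $s$. Write $\psi=\psi(s)$. Applying~\eqref{eq:psi} to the level sets of $g_0^2$, and then Cauchy--Schwarz, gives $\|g_0^--g_0^+\|\ge\psi\|g_0\|$. Therefore
\[
7\mathcal D\ge\psi^2\|g_0\|^2\ge\psi^2\big(\|v\|^2-8/s\big)\ge\psi^2\big(\|u\|^2-\tfrac43\mathcal D-8/s\big).
\]
It follows that
\[
\|H^2u\|^2-8/s\le(1-\psi^2/9)\big(\|u\|^2-8/s\big).
\]
If $\|u\|^2\le2$, then $\|H^iu\|^2\le9/s$ for all $i\ge2\lceil9\psi^{-2}\log(2s)\rceil$. By reversal the same is true of the adjoint $H^*$.

The initial density $u$ in the statement has $\|u\|^2\le2$, and so does $u_y=1_{\{\text{end}=y\}}/m'(y)$. The probability in question is $m'(y)\langle H^iu,(H^*)^{i'}u_y\rangle$ whenever $i+i'=t-1$. Choose $i$ and $i'$ as equal as possible.
\end{proof}

\section{A hierarchy of blocks}\label{sec:hier}

Assume~\eqref{eq:iso}. Decreasing $d$ if necessary, we may take $2<d\le3$. We build block systems $\B_k$ whose blocks are walks of length at most about $\ell_k$, with ends spread over a mass of about $\ell_k^d$.

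Spreading alone is not enough, because both travelers could happen to fill the same region densely. We exclude this by requiring different parts of a block to stay far apart. For nonconsecutive parts, this costs a set of negligible measure. For consecutive parts it would cost a constant factor at each junction, and this is the reason for conflicts and for Lemma~\ref{lem:coupling}.

\subsection{Parameters}

Put $\alpha=(d-2)/3$, fix an integer $p\ge3+4/\alpha$, and let $\delta=\alpha/(4(p+1))$, so that $\delta<\alpha/16$. For $k\ge0$, set
\[
\ell_k=\exp\big((1+\delta)^k\big),\qquad L_k=\ell_k^\delta,\qquad a_k=(k+3)^{-2}.
\]
Thus $\ell_{k+1}=L_k\ell_k$. Let $\phi_0(s)=(c_0/\Delta)s^{-1/d}$. Define $\psi_k$ from $\phi_k,L_k,a_k$ by~\eqref{eq:psi}, and put $\phi_{k+1}=\psi_k/4$. Let $T_k$ be the number $T(\ell_{k+1}^d)$ of Lemma~\ref{lem:spread} for $\psi_k$, and set
\[
t_k=2T_k+1,\qquad\epsilon_k=\frac{a_k}{60L_k^2t_k},\qquad M_k=(t_k+2)\Big\lceil3L_k\log\frac{2(t_k+2)}{\epsilon_k}\Big\rceil.
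\]

In statements about level $k$, we write $X\lesssim Y$ if $X\le e^{C(k+1)^3}Y$ with $C=C(d,c_0,\Delta)$. This factor is $\ell_k^{o(1)}$ as $k\to\infty$.

Unrolling the recursion gives
\[
\psi_k(s)\ge\min\big\{1,L_0\cdots L_k\,\phi_0(4^{k+1}s)\big\}\prod_{j=0}^k\frac{c\,a_j}{4\log^3(4^{k+1}s)}.
\]
Since $L_0\cdots L_k=\ell_{k+1}/e$, we get $\psi_k(\ell_{k+1}^d)\ge e^{-C(k+1)^2}$. Hence $t_k$ and $M_k/L_k$ are at most $e^{C(k+1)^2}$, and
\begin{equation}\label{eq:sizes}
t_k\lesssim1,\qquad M_k\lesssim\ell_k^\delta,\qquad\epsilon_k^{-1}\lesssim\ell_k^{2\delta},\qquad M_0\cdots M_{k-1}\lesssim\ell_k.
\end{equation}

Finally, fix a large integer $k_0=k_0(d,c_0,\Delta)$. None of the implicit constants below depends on $k_0$. So, for $k\ge k_0$, they can be absorbed by any fixed positive power of $\ell_k$.

\subsection{The construction}

At level $0$ the blocks are the oriented edges, with weight one and no conflicts. By~\eqref{eq:iso}, $\phi_0$ is a profile. Put $K_0(x,v)=E_x^0\N(\omega,v)$.

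Suppose that level $k$ has been constructed, with profile $\phi_k$ and data $\sigma_k,m_k,P^k_x,K_k$. Define
\[
H_k(x,v)=E_x^kK_k(\omega^+,v).
\]
For $k_0\le j\le k$ and $z\in V$, the \emph{test density} $\rho_{j,z}$ is $\ell_j^\alpha H_j(z,\cdot)$. Put $\tau_{k,j}=\ell_j^{\alpha/2}\ell_k^{-2\delta}$. Two level $k$ blocks $\omega,\omega'$ are \emph{near} if
\[
\min\{\rho_{j,z}(\omega),\rho_{j,z}(\omega')\}>\tau_{k,j}\qquad\text{for some }z\in V\text{ and }k_0\le j<k.
\]
Otherwise they are \emph{far}. Nearness will be estimated by the symmetric bilinear form
\[
\langle u,u'\rangle_k=\sum_{k_0\le j<k}\tau_{k,j}^{-p-1}\sum_z(\rho_{j,z}\cdot u)(\rho_{j,z}\cdot u').
\]

Apply Section~\ref{sec:dual} with $L=L_k$ and $a=a_k$, obtaining $R_k$ and $m_k'$. Let
\[
\widetilde\sigma=R_k^{(t_k)}+R_k^{(t_k+1)}.
\]
Its start has distribution $2m_k'$, and $\widetilde P_x$ denotes the conditional law given the start $x$. We view a chain as a sequence $(\omega_1,\dots,\omega_r)$ of level $k$ blocks, with endpoints $x_0,\dots,x_r$. Define
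\begin{equation}\label{eq:K}
K_{k+1}(x,v)=\widetilde E_x\sum_{i=1}^rK_k(x_{i-1},v).
\end{equation}
The sequence is \emph{good} if the following four conditions hold.
\begin{itemize}
\item[(G1)] $r\le M_k$.
\item[(G2)] $\omega_i$ and $\omega_{i'}$ are far whenever $|i-i'|\ge2$.
\item[(G3)] For $i\ge2$, the blocks near $\omega_i$ have $P^k_{x_0}$-measure at most $\ell_k^{-\alpha/2}$. For $i\le r-1$, they have $P^k_{x_r}$-measure at most $\ell_k^{-\alpha/2}$.
\item[(G4)] $\langle K_{k+1}(x_0,\cdot),K_{k+1}(x_r,\cdot)\rangle_{k+1}\le\ell_{k+1}^{-\alpha}$.
\end{itemize}
Goodness is invariant under reversal. The form in (G4) involves only test densities of levels at most $k$. For $k<k_0$, conditions (G2)--(G4) are vacuous.

The blocks of level $k+1$ are the good sequences of positive weight, and $\sigma_{k+1}$ is the restriction of $\widetilde\sigma$ to them. Each is a walk in $G$, by concatenation. Two such blocks $(\omega_i)$ and $(\omega'_{i'})$ with the same start \emph{conflict} if $\omega_1$ conflicts with $\omega'_1$, or if $\omega_i$ is near $\omega'_{i'}$ for some $(i,i')\ne(1,1)$. There are no conflicts up to level $k_0+1$.

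We shall prove by induction that each level is a block system with profile $\phi_k$, and that
\begin{equation}\label{eq:mostgood}
\widetilde P_x(\text{not good})\le a_k/20\qquad\text{for all }x.
\end{equation}
The next subsection concerns any level $k$ that has been reached in this induction. For such a level, \eqref{eq:mostgood} is known at all earlier steps. At each of those steps, \eqref{eq:mostgood} and (C2) give
\begin{equation}\label{eq:compare}
m_k'\le m_{k+1}\le2m_k',\qquad P_x^{k+1}\le(1+a_k)\widetilde P_x,\qquad P_x^{k+1}(\omega_1\in\cdot)\le(1+4a_k)P_x^k.
\end{equation}

\subsection{Moments of the $\rho$-length}

\begin{lemma}\label{lem:kernels}
At level $k$, for all blocks $\omega$ and all vertices $x,y,v$,
\begin{gather*}
\|\N(\omega,\cdot)\|_1\lesssim\ell_k,\qquad m_k(y)\lesssim\ell_k,\qquad P_x^k(\omega^+=y)\lesssim m_k(y)\,\ell_k^{-d},\\
E_x^k\N(\omega,v)\le6^kK_k(x,v),\qquad\|K_k(x,\cdot)\|_1\lesssim\ell_k,\qquad\sum_ym_k(y)K_k(y,v)\lesssim\ell_k.
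\end{gather*}
The last two bounds also hold for $H_k$, and $H_k(x,v)\lesssim\ell_k^{1-d}$. Consequently, for $k\ge k_0$,
\begin{equation}\label{eq:test}
\|\rho_{k,z}\|_2\le1,\qquad\|\rho_{k,z}\|_\infty\lesssim\ell_k^{-1-2\alpha},\qquad\|\rho_{k,z}\|_1+\sup_v\sum_{z'}\rho_{k,z'}(v)\lesssim\ell_k^{1+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
The first line follows from (G1), \eqref{eq:sizes}, \eqref{eq:mprime}, \eqref{eq:compare} and Lemma~\ref{lem:spread}. The bound on $E_x^k\N$ follows by induction from (C2), \eqref{eq:K} and~\eqref{eq:compare}.

In passing from $K_k$ to $K_{k+1}$, the bound on row sums is multiplied by at most $\sup_x\widetilde E_xr\le3L_k(t_k+1)$. For column sums, (C3) gives
\begin{equation}\label{eq:columns}
\sum_x2m_k'(x)K_{k+1}(x,v)=2L_k(2t_k+1)\sum_ym_k(y)K_k(y,v).
\end{equation}
This proves the second line. The endpoint kernel of $P^k$ preserves $m_k$, so the same two bounds hold for $H_k$. The third bound of the first line gives $H_k\lesssim\ell_k^{1-d}$.

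Finally, $\|H_k(z,\cdot)\|_2^2\lesssim\ell_k^{2-d}=\ell_k^{-3\alpha}$. Together with $m_k\ge1$, these bounds give~\eqref{eq:test}.
\end{proof}

Let $\theta=\ell_{k_0}^{-1-\alpha}$. For $k\ge k_0$, call a density $\rho$ \emph{$k$-small} if
\[
\|\rho\|_\infty\le\theta\qquad\text{and}\qquad\|H_j\rho\|_\infty\le\ell_j^{-3\delta}\quad\text{for }k_0\le j<k.
\]
Every test density is $k$-small. Indeed, \eqref{eq:test} gives $\|\rho_{i,z}\|_\infty\le\theta$, and Cauchy--Schwarz gives $\|H_j\rho_{i,z}\|_\infty\le\ell_j^{-\alpha}$.

\begin{lemma}\label{lem:exp}
If $k\ge k_0$ and $\rho$ is $k$-small, then
\[
E_x^k\big[e^{\rho(\omega)}-1\big]\le\min\big\{1/20,\;12^{k+1}K_k\rho(x)\big\}.
\]
\end{lemma}

\begin{proof}
Let $\xi_k=1+1/k$ and $\zeta_k(x)=E_x^k[e^{\xi_k\rho(\omega)}-1]$. We prove the bound for $\zeta_k$ by induction. At level $k_0$, every block has $\rho(\omega)\lesssim\ell_{k_0}^{-\alpha}$. Thus $\|\zeta_{k_0}\|_\infty\lesssim\ell_{k_0}^{-\alpha}$, and $\zeta_{k_0}\le4\cdot6^{k_0}K_{k_0}\rho$.

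Suppose that the bound holds at level $k$ and that $\rho$ is $(k+1)$-small. Under $\widetilde P_x$, put
\[
Z_i=e^{\xi_k\rho(\omega_i)}-1\quad\text{for }i\le\min\{r,M_k\},\qquad Z_i=0\quad\text{otherwise},
\]
and let $Y_i=\prod_{j>i}(1+Z_j)$. Write $\widetilde E[\,\cdot\mid i]$ for conditioning on the history through block $i$.

The induction hypothesis gives
\begin{equation}\label{eq:twostep}
E_y^k\zeta_k(\omega^+)\le12^{k+1}H_k\rho(y)\le12^{k+1}\ell_k^{-3\delta}\qquad\text{for all }y.
\end{equation}
Use (C2) once for $Z_{i+1}$, and twice for each later term. Since $M_k\lesssim\ell_k^\delta$, we obtain
\[
\widetilde E\Big[\sum_{j>i}Z_j\,\Big|\,i\Big]\le3\zeta_k(x_i)+\ell_k^{-\delta}\le\frac12.
\]
Now $Y_i=1+\sum_{j>i}Z_jY_j$. As in Khas'minskii's lemma, backward induction on $i$ gives
\begin{equation}\label{eq:khas}
\widetilde E[Y_i-1\mid i]\le2\,\widetilde E\Big[\sum_{j>i}Z_j\,\Big|\,i\Big]\le1.
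\end{equation}
Taking $i=0$, and using (C2), \eqref{eq:K} and~\eqref{eq:compare}, we find
\[
\zeta_{k+1}(x)\le12\,\widetilde E_x\sum_{i=1}^r\zeta_k(x_{i-1})\le12^{k+2}K_{k+1}\rho(x).
\]

For the uniform bound, let $Y=\widetilde E[Y_1-1\mid1]$. By~\eqref{eq:twostep} and~\eqref{eq:khas}, $0\le Y\le1$ and $\widetilde E_xY\le8\ell_k^{-\delta}$. Hence
\begin{align*}
\zeta_{k+1}(x)&\le(1+a_k)\Big(\widetilde E_x\big[e^{\xi_{k+1}\rho(\omega_1)}-1\big]+\widetilde E_x\big[e^{\xi_{k+1}\rho(\omega_1)}Y\big]\Big)\\
&\le(1+4a_k)\zeta_k(x)+4\big(8\ell_k^{-\delta}\big)^{1/(k+1)^2}.
\end{align*}
The last step uses H\"older's inequality, with the conjugate exponents $\xi_k/\xi_{k+1}$ and $(k+1)^2$. Both $a_k$ and the last term are summable in $k$. So, for $k_0$ large, iterating from level $k_0$ keeps $\|\zeta_k\|_\infty$ below $1/20$.
\end{proof}

\begin{lemma}\label{lem:near}
For nonnegative $u,u'$,
\begin{equation}\label{eq:form}
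\langle u,u'\rangle_k\lesssim\ell_k^\alpha\|u\|_1\|u'\|_\infty.
\end{equation}
Moreover, let $\omega$ be a level $k$ block.
\begin{itemize}
\item[(a)] If $\nu$ has law $P_x^k$, for any $x$, and then $\nu'$ has law $P^k_{\nu^+}$, the probability that $\nu'$ is near $\omega$ is $\lesssim\ell_k^{-2\alpha}$.
\item[(b)] If $\nu,\nu'$ are independent with laws $P^k_{\omega^-}$ and $P^k_{\omega^+}$, the probability that they are near is $\lesssim\ell_k^{-\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
All assertions are trivial for $k\le k_0$. By the choice of $p$ and $\delta$, we have $\tau_{k,j}^{-p-1}\ell_j^{2+2\alpha}\le\ell_k^{\alpha}$. With~\eqref{eq:test}, this gives~\eqref{eq:form}.

Since test densities are $k$-small, Lemma~\ref{lem:exp} gives
\[
E_y^k\big[\rho_{j,z}(\nu')^p\big]\le p!\,12^{k+1}K_k\rho_{j,z}(y).
\]
The indicator that $\omega$ and $\nu'$ are near is at most $\sum_{j,z}\tau_{k,j}^{-p-1}\rho_{j,z}(\omega)\rho_{j,z}(\nu')^p$. Therefore
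\[
P_y^k(\nu'\text{ is near }\omega)\lesssim\langle\N(\omega,\cdot),K_k(y,\cdot)\rangle_k.
\]
Averaging over $y=\nu^+$ replaces $K_k(y,\cdot)$ by $H_k(x,\cdot)$. Then~\eqref{eq:form} bounds the result by $\ell_k^{\alpha+2-d}=\ell_k^{-2\alpha}$, which is (a).

For (b), apply the same inequality with $\nu$ in place of $\omega$, and average over $\nu$. By Lemma~\ref{lem:kernels}, the result is $\lesssim\langle K_k(\omega^-,\cdot),K_k(\omega^+,\cdot)\rangle_k$. Condition (G4) for $\omega$ finishes the proof.
\end{proof}

\subsection{The inductive step}

A large set may be crossed by only a tiny fraction of the chains. To preserve the profile, we therefore need chains to be good even when one of their blocks is prescribed.

\begin{lemma}\label{lem:good}
Given any mark, as in (C3), a chain of $t_k$ or $t_k+1$ runs fails to be good with probability at most $\epsilon_k$.
\end{lemma}

\begin{proof}
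Cutting the marked run at the mark, we cover the chain by at most $t_k+2$ pieces. Each piece stops after each of its blocks with probability at least $1/(3L_k)$. By the choice of $M_k$, (G1) fails with probability at most $\epsilon_k/2$. This suffices for $k<k_0$, so let $k\ge k_0$.

Extend the sequence at both ends, by independent blocks of laws $P^k_{x_0}$ and $P^k_{x_r}$. Number the positions relative to the mark, which is at $0$. The extended forward and backward parts are still independent and still satisfy the bound $3P_x^k$ of (C2). Consider two positions $i,i'$ with $i'\ge i+2$.
\begin{itemize}
\item If $i'\ge2$, condition on everything up to position $i'-2$ and use Lemma~\ref{lem:near}(a).
\item If $i\le-2$, argue in the same way in reverse.
\item Otherwise $(i,i')=(-1,1)$, and we use Lemma~\ref{lem:near}(b) for the marked block.
\end{itemize}
In each case, the probability that both blocks exist and are near is $\lesssim\ell_k^{-\alpha}$. So the probability of such a near pair within distance $M_k+1$ of the mark is $\lesssim\ell_k^{2\delta-\alpha}$.

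If (G1) holds and (G2) or (G3) fails, then such a pair occurs with conditional probability at least $\ell_k^{-\alpha/2}$ over the two added blocks. Hence this case has probability $\lesssim\ell_k^{2\delta-\alpha/2}$.

For (G4), note that at least $T_k$ complete runs lie on one side of the marked run, say after it. Condition on the chain through the marked run. This fixes $x_0$, and Lemma~\ref{lem:spread} shows that $x_r$ has law at most $9m_k'\ell_{k+1}^{-d}$. By~\eqref{eq:columns}, the conditional mean of $K_{k+1}(x_r,v)$ is $\lesssim\ell_{k+1}^{1-d}$. Also $\|K_{k+1}(x_0,\cdot)\|_1\lesssim\ell_{k+1}$. The bound~\eqref{eq:form} holds for $\langle\cdot,\cdot\rangle_{k+1}$, since its proof uses only test densities of levels at most $k$. So the left side of (G4) has mean $\lesssim\ell_{k+1}^{-2\alpha}$, and (G4) fails with probability $\lesssim\ell_{k+1}^{-\alpha}$.

Since $4\delta<\alpha/2$ and $\epsilon_k^{-1}\lesssim\ell_k^{2\delta}$, the last two failure probabilities sum to at most $\epsilon_k/2$ when $k_0$ is large.
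\end{proof}

\begin{lemma}\label{lem:step}
Inequality~\eqref{eq:mostgood} holds, and level $k+1$ is a block system with profile $\phi_{k+1}$.
\end{lemma}

\begin{proof}
Given a mark in the first run, the marked block is the first block with probability at least $1/(3L_k)$. By Lemma~\ref{lem:good}, a chain with any prescribed first block and first drift is therefore bad with probability at most $3L_k\epsilon_k\le a_k/20$. This proves~\eqref{eq:mostgood} and~\eqref{eq:compare}. In particular $m_{k+1}\ge1$. By (G1), finitely many blocks start at each vertex.

Next we check the profile. Take a chain of $t_k+1$ runs whose first run crosses a finite set $S$. Then either the whole chain crosses $S$, or the chain with its first run deleted does. By (C1),
\[
\widetilde\sigma(\partial S)\ge R_k(\partial S).
\]
A chain that crosses $S$ contains a level $k$ block that crosses $S$. Mark such a block. By (C3), Lemma~\ref{lem:good} and Lemma~\ref{lem:expansion},
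\[
\widetilde\sigma(\partial S)-\sigma_{k+1}(\partial S)\le\epsilon_k\,2L_k(2t_k+1)\,\sigma_k(\partial S)\le30\,\epsilon_kL_k^2t_k\,R_k(\partial S)\le\tfrac12R_k(\partial S).
\]
Thus, if $m_{k+1}(S)\le s$,
\[
\sigma_{k+1}(\partial S)\ge\tfrac12\psi_k(s)\,m_k'(S)\ge\phi_{k+1}(s)\,m_{k+1}(S).
\]

It remains to bound conflicts. Let $\eta_k$ be the supremum, over level $k$ blocks $\omega$, of the $P^k_{\omega^-}$-measure of the blocks in conflict with $\omega$. Fix a level $k+1$ block $(\omega_i)$ starting at $x$, and sample $(\omega'_{i'})$ from $P_x^{k+1}$. There are three ways to conflict.
\begin{itemize}
\item By~\eqref{eq:compare}, $\omega'_1$ conflicts with $\omega_1$ with probability at most $(1+4a_k)\eta_k$.
\item By (G3) for the fixed block, $\omega'_1$ is near some $\omega_i$ with $i\ge2$ with probability $\lesssim\ell_k^{\delta-\alpha/2}$.
\item By (C2) and Lemma~\ref{lem:near}(a), some $\omega'_{i'}$ with $i'\ge2$ is near some $\omega_i$ with probability $\lesssim\ell_k^{2\delta-2\alpha}$.
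\end{itemize}
Hence $\eta_{k+1}\le(1+4a_k)\eta_k+\ell_k^{-\delta}$ for $k\ge k_0$, while $\eta_k=0$ for $k\le k_0$. For $k_0$ large, this keeps $\eta_k$ below $1/100$.
\end{proof}

This completes the construction of all levels.

\subsection{Blocks are thin}

\begin{lemma}\label{lem:thin}
Let $k\ge k_0$, and let $A$ be the vertex set of a level $k$ block. Then $\theta1_A$ is $k$-small.
\end{lemma}

\begin{proof}
Fix $z\in V$ and $j\ge k_0$, and write $\rho=\rho_{j,z}$. For $i>j$, let $S_i$ be the supremum of the total $\rho$-length of either one level $i$ block, or two nonconflicting level $i$ blocks with a common start. By Lemma~\ref{lem:kernels},
\[
S_{j+1}\lesssim\ell_{j+1}\ell_j^{-1-2\alpha}=\ell_j^{\delta-2\alpha},
\]
so $S_{j+1}\le1$.

Take two nonconflicting level $i+1$ blocks with a common start. Reverse one and follow it by the other. This gives a sequence of at most $2M_i$ level $i$ blocks. By (C1), (G2) and the definition of conflict, its consecutive terms meet without conflict and its nonconsecutive terms are far. The same is true of a single level $i+1$ block.

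The terms of $\rho$-length greater than $\tau_{i,j}$ are pairwise near. Hence there are at most two of them, and if there are two, they are consecutive. It follows that $S_{i+1}\le S_i+2M_i\tau_{i,j}$. For $k>j$ we conclude that
\[
S_k\le1+\ell_j^{\alpha/2}\sum_{i>j}2M_i\ell_i^{-2\delta}\le2\ell_j^{\alpha/2}.
\]
Therefore $H_j1_A(z)\le\ell_j^{-\alpha}S_k\le2\ell_j^{-\alpha/2}\le\ell_j^{-3\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:exp} and~\ref{lem:thin}, for $k\ge k_0$, every vertex $x$, and every level $k$ block $\omega'$,
\[
E_x^k\,e^{\theta|\omega\cap\omega'|}\le21/20.
\]
Erase loops from each block, and let $\mu_x^k$ be the law of the resulting simple path under $P_x^k$. Loop erasure can only decrease the overlap.

By Lemma~\ref{lem:kernels}, $P_x^k(\omega^+=y)\lesssim\ell_k^{1-d}$, which tends to zero. Since $G$ is locally finite, the length of the path tends to infinity in probability. By a diagonal argument, along some subsequence the laws of all initial segments converge, for every $x$. The limits define probability measures $\mu_x$ on $\Gamma(x)$. The exponential bound passes to the limit for initial segments of each fixed length, and then to whole paths by monotone convergence.
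\end{proof}

\section{Connections to symmetry breaking and transience}\label{sec:conn}

\subsection{The XY model}

Let $\Omega\subset V$ be finite and let $\beta>0$. The \emph{XY model} is the probability measure on angles $\vartheta\in(\mathbb{R}/2\pi\mathbb{Z})^\Omega$ with density proportional to
\[
\exp\Big(\beta\sum_{xy}\cos(\vartheta_x-\vartheta_y)\Big).
\]
The sum is over edges meeting $\Omega$, and $\vartheta=0$ outside $\Omega$. The model \emph{magnetizes} at $\beta$ if $\inf_{\Omega\ni o}\langle\cos\vartheta_o\rangle_{\Omega,\beta}>0$ for some vertex $o$.

Let $r(\beta)$ be the mean of $\cos Z$, where the angle $Z$ has density proportional to $e^{\beta\cos Z}$. Then $r(\beta)=1-O(1/\beta)$.

\begin{theorem}\label{thm:XY}
Suppose that $G$ satisfies~\eqref{eq:iso} with $d>2$, and let $\theta$ be as in Theorem~\ref{thm:main}. If $r(\beta)^2\ge e^{-\theta}$, then
\[
\langle\cos\vartheta_o\rangle_{\Omega,\beta}\ge r(\beta)^{1/\theta}\qquad\text{for all finite }\Omega\text{ and all }o\in\Omega.
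\]
\end{theorem}

\begin{proof}
The passage from paths to magnetization is the argument of~\cite{AMMSS,GS}, which we include for completeness. For antisymmetric phases $A_{xy}$, let $\langle\cdot\rangle_A$ denote the model with interaction $\cos(\vartheta_x-\vartheta_y-A_{xy})$. The inequality of Messager, Miracle-Sol\'e and Pfister~\cite{MMP} states that $\langle\cos\vartheta_o\rangle_A\le\langle\cos\vartheta_o\rangle_0$ for all $A$. Rotating $\vartheta_o$ only changes the phases, so
\[
|\langle e^{i\vartheta_o}\rangle_A|\le\langle\cos\vartheta_o\rangle_0.
\]

Let $\vartheta^*$ be uniform on $\Omega$ and zero elsewhere. Put $A_{xy}=\vartheta^*_x-\vartheta^*_y+Z_{xy}$, where $Z_{yx}=-Z_{xy}$ and the $Z_{xy}$ are otherwise independent copies of $Z$. The conditional law of $\vartheta^*$ given $A$ is $\langle\cdot\rangle_A$. Write $r=r(\beta)$, stop each path when it leaves $\Omega$, and define
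\[
W=\int\prod_{xy\in\gamma}\frac{e^{iA_{xy}}}{r}\,d\mu_o(\gamma).
\]
The sum of the $A_{xy}$ along $\gamma$ telescopes, so $\mathbb{E}[We^{-i\vartheta_o^*}]=1$. In $\mathbb{E}|W|^2$, an edge used by only one of the two paths contributes the factor $1$, and a shared edge contributes a factor of absolute value at most $r^{-2}$. By Jensen's inequality,
\[
\mathbb{E}|W|^2\le\iint r^{-2|\gamma\cap\gamma'|}\,d\mu_o\,d\mu_o\le2^{\log(r^{-2})/\theta}\le r^{-2/\theta}.
\]
Since $W$ is a function of $A$,
\[
1\le\mathbb{E}\big[|W|\,|\langle e^{i\vartheta_o}\rangle_A|\big]\le r^{-1/\theta}\langle\cos\vartheta_o\rangle_0.\qedhere
\]
\end{proof}

\subsection{Transitive graphs}

\begin{theorem}\label{thm:transitive}
For an infinite, connected, locally finite, vertex-transitive graph, the following are equivalent.
\begin{itemize}
\item[(i)] Simple random walk is transient.
\item[(ii)] The graph has exponential intersection tails.
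\item[(iii)] The XY model magnetizes for all large $\beta$.
\end{itemize}
\end{theorem}

\begin{proof}
By the theorems of Gromov, Trofimov and Varopoulos, the balls of a transient transitive graph have volume at least a constant times the cube of their radius~\cite[Section~5]{Woess}. On a transitive graph, such growth implies~\eqref{eq:iso} with $d=3$~\cite{CSC,SC}. So (i) implies (ii) and (iii), by Theorems~\ref{thm:main} and~\ref{thm:XY}.

The converses are classical. Under (ii), averaging the unit flows along the random path gives a flow of finite energy, so the graph is transient~\cite[Chapter~2]{LP}. For (iii), the McBryan--Spencer bound~\cite{MS} states that for every real $u$ vanishing outside $\Omega$,
\[
\langle\cos\vartheta_o\rangle_{\Omega,\beta}\le\exp\Big(-u(o)+\beta\sum_{xy}\big(\cosh(u(x)-u(y))-1\big)\Big).
\]
A recurrent graph has finitely supported $u$ with $u(o)$ arbitrarily large and Dirichlet energy at most one. So it does not magnetize.
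\end{proof}

\section{Related work}\label{sec:related}

Exponential intersection tails were first used on $\mathbb{Z}^d$ for $d\ge4$, by Cox and Durrett~\cite{CD}, following an idea of Kesten. They were established for $\mathbb{Z}^3$ in~\cite{BPP}, for certain wedges in $\mathbb{Z}^3$ by H\"aggstr\"om and Mossel~\cite{HM}, and for the Heisenberg group by Benjamini and Schramm~\cite{BS}. Cayley graphs of exponential growth inherit the property from the subtrees constructed by Lyons~\cite{Lyons}. To our knowledge, it was not known for general groups of intermediate growth, nor under~\eqref{eq:iso} for any finite $d$.

Symmetry breaking on $\mathbb{Z}^d$, $d\ge3$, is due to Fr\"ohlich, Simon and Spencer~\cite{FSS}. The route through EIT is due to Garban and Spencer~\cite{GS}, building on~\cite{AMMSS}. Absence of magnetization on recurrent graphs is proved in~\cite{MW}. Pemantle and Steif~\cite{PS} showed that on trees, transience alone does not suffice for magnetization.

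For percolation, isoperimetry is known to give $p_c<1$. This was proved for $d>4$ by Duminil-Copin, Goswami, Raoufi, Severo and Yadin~\cite{DGRSY}, for $d>2$ by Easo, Severo and Tassion~\cite{EST}, and for $d>1$ by Hartarsky, Severo and Teixeira~\cite{HST}. Hutchcroft~\cite{Hut} proved transience of highly supercritical clusters for $d>4$. EIT is a stronger requirement than $p_c<1$, as $\mathbb{Z}^2$ shows, and none of these results is used here.

Several ingredients have earlier sources. Randomizing a drift at every scale is the idea behind the paths of~\cite{HM}. Rounding a dual metric to a partition follows Leighton and Rao~\cite{LR} and~\cite{CKR}. Building expansion from single-commodity flows is in the spirit of~\cite{KRV}, and accelerating a chain by letting it remember a flow is the lifting of~\cite{CLP}. The objects-and-densities form of the duality is taken from~\cite{ABPPW}.

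\section{Discussion}

Modulus enters the proof at two levels. Max-flow min-cut provides a fast exit from one set, and a second duality combines these exits into one law that serves all sets. The hypothesis $d>2$ is used only through $\alpha>0$, which says that two pieces of length $\ell$, each spread over a volume $\ell^d$, rarely meet.

Several questions remain. The constant $\theta$ obtained here is very small, and we have not tried to estimate it. It would be interesting to know the weakest isoperimetric profile that forces EIT, and whether a uniform lower bound on the $p$-modulus of the families $\Gamma(x)$, for some $p>2$, is enough.

For spin systems, Theorem~\ref{thm:XY} relies on the inequality of~\cite{MMP}, and it does not extend as it stands to spins on higher-dimensional spheres. Finally, Peres has conjectured (see~\cite{PS}) that the XY model on a general graph has a phase transition exactly when percolation with some parameter below one has transient clusters. That conjecture concerns graphs with no isoperimetric hypothesis, and it is not settled here.

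\end{document}
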